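# Sound Damping and Brownian Motion for a Gas at Fixed Density.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider a gas of particles in $d\ge3$ which move on straight lines and undergo elastic collisions of finite range at random times. The density and the collision rate are arbitrary and are not rescaled. We prove that a tagged particle converges, under diffusive scaling, to a non-degenerate Brownian motion. We also prove that the equilibrium fluctuations of mass, momentum and energy, with the Euler waves factored out, converge to the Ornstein-Uhlenbeck process of the linearized compressible Navier-Stokes equations. This gives the Landau-Placzek formula for the density correlations. The collisions do not act on the positions and stop in empty regions, so no spectral gap is available. We replace it by a commutator estimate for the free flight.

**Key Words:** Fluctuations, Tagged Particle, Landau-Placzek Formula, Hypocoercivity.

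**MSC Classification:** 60K35, 82C22, 82C40

## 1. Introduction.

We study a gas of point particles which fly freely and collide in pairs. Two particles within distance $R$ may collide, and when they do their velocities change as for two hard spheres in contact. Only the times of the collisions are random. This mechanism goes back to Povzner [P], and it conserves mass, momentum and energy.

Statistical mechanics makes two predictions about such a gas in equilibrium (see [S], Part I). A tagged particle should perform a Brownian motion. A density fluctuation of small wave vector $k$ should split into a standing heat mode and two sound waves, so that its time correlation is given by the Landau-Placzek formula
$$\frac{\gamma-1}{\gamma}\,e^{-D_T|k|^2t}+\frac1\gamma\,e^{-\Gamma|k|^2t}\cos(c|k|t).\tag{1.1}$$
We prove both predictions in $d\ge3$, at every density and every collision rate, with finite and positive Green-Kubo coefficients.

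Two time scales appear in (1.1): sound oscillates in a time $|k|^{-1}$ and is damped in a time $|k|^{-2}$. Benois, Esposito and Marra [BEM] met this difficulty for a lattice gas and solved it, building on [EP], as follows. One composes the fluctuation field with the backward Euler group. Any matrix is the sum of its projection on the commutant of the Euler operator and of a commutator, and the commutator disappears in the time average.

We use this idea twice. At the macroscopic level we use it as in [BEM]. At the microscopic level we apply it to the free flight, in order to compensate for the degeneracy of the noise. A matrix example shows how. Let $A=-A^*$ and let $u$ solve $(\lambda-A+B^*B)u=f$. If $Z\ge0$ has zero projection on the commutant of $A$, then $Z=[A,K]$ with $K=K^*$, and
$$\langle u,Zu\rangle=2\,{\rm Re}\,\langle Ku,\,f-\lambda u-B^*Bu\rangle .\tag{1.2}$$
So $\langle u,Zu\rangle$ can be estimated by the dissipation even if $Z$ is not dominated by $B^*B$.

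In our case $A$ is the free flight and $Z$ counts the pairs of arguments of a Poisson chaos kernel which are within the collision range. Its time average vanishes because free particles separate. Once $Z$ is controlled, the Dirichlet form can be compared with that of the linearized Boltzmann operator. The comparison loses a factor $n^2$ on the $n$-th chaos. This is the borderline loss, and we show that it still suffices to construct correctors.

Viscous hydrodynamics has been derived for lattice gases whose particles perform random walks [EMY], [QY], [BEM]. Those proofs rest on the non-gradient method [V] and on its asymmetric version [LY], [CLO], which need a noise acting on the positions as well (see the discussion in [O]). For Newtonian particles with a conservative noise on the velocities, [OVY] reaches the Euler scale. The diffusive scale is reached in [OT] with a noise which destroys momentum and energy. For deterministic hard spheres, Brownian motion [BGS], equilibrium fluctuations [BGSS] and fluid equations [DHM] have been obtained in the Boltzmann-Grad limit, where the volume fraction tends to zero. To our knowledge, neither of our two limit theorems was known at fixed density for an interacting gas with free flight and all the mechanical conservation laws. We do not treat pair potentials or unbounded collision rates, and we take the box much larger than the wave length.

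Several tools are borrowed. The operator $K$ combines a one-particle term, standard in hypocoercivity [DMS], with a pair term in the spirit of the interaction functionals of [Bo] and [CKSTT]. The truncation in the chaos degree comes from [LY], and the forward-backward martingale argument from [SVY].

Section 2 introduces the model and the currents, and Section 3 contains the results. In Section 4 we identify the limits. Section 5 proves the Boltzmann-Gibbs principle, the existence of correctors and tightness. The one-particle estimates and the averaging lemma are in the Appendix.

## 2. Model and currents.

Let $d\ge3$ and let $\mathbb T_\ell$ be the torus of side $\ell$. A particle has a state $z=(x,v,s)\in\mathbb T_\ell\times\mathbb R^d\times\{\pm1\}$. The color $s$ never changes and does not affect the motion; it is the usual device for following a tagged particle. For two states put $y=x-x'$, $w=v-v'$ and $\hat y=y/|y|$. A collision keeps the positions and replaces the velocities by
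$$v_*=v-(w\cdot\hat y)\hat y,\qquad v'_*=v'+(w\cdot\hat y)\hat y .$$
It occurs at rate $Wb$, where $W=W(|y|)$ and $b=\min(|w\cdot\hat y|,b_0)$. We assume that $b_0>0$ and that $W\ge0$ is bounded, supported in $[0,R]$ and has positive integral. We write $\Delta$ for the change of a function in a collision. The generator on finite configurations $\omega=\{z_i\}$ is
$$\mathcal L=A+S,\qquad A=\sum_iv_i\cdot\nabla_{x_i},\qquad S=\sum_{i<j}(Wb)_{ij}\,\Delta_{ij}.$$

The process $\omega_t$ starts from the Poisson measure of intensity $\mu=dx\,M(v)dv\,ds$, where $M$ is the standard Gaussian density and $ds$ is the uniform probability. This measure is invariant, and $\mathcal L^*=-A+S$. Since $W$ and $b_0$ are arbitrary, a change of units reduces any density and temperature to this case. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product (antilinear in the first argument) and the norm of the relevant $L^2$ space.

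The *tagged gas* is obtained by adding one particle $z_0$ of law $\ell^{-d}\mu$. It is stationary. If $\check f(z_0,\omega)$ does not depend on the colors, put
$$f(\omega)=\ell^{-d/2}\sum_is_i\,\check f(z_i,\omega\setminus z_i).\tag{2.1}$$
By the Mecke formula, $\check f\mapsto f$ is an isometry onto the functions which are linear in the colors. It intertwines the two versions of $A$ and of $S$.

Throughout the paper
$$\varepsilon\to0,\qquad\lambda=\varepsilon^2,\qquad\ell\ge1/\lambda .$$
The constants $C,c_0>0$ do not depend on $\varepsilon$ or $\ell$.

*Chaos expansion*

We refer to [LP] for the following facts. Every $u\in L^2$ is an orthogonal sum $\sum_nu_n$, where $u_n$ is the $n$-fold compensated Poisson integral $I_n$ of a symmetric kernel. We put $\mathcal Nu_n=nu_n$. The difference operator $\partial_zu(\omega)=u(\omega\cup z)-u(\omega)$ lowers the degree by one, and $\int\|\partial_zu_n\|^2\mu(dz)=n\|u_n\|^2$. The operator $A$ preserves the degree and acts on kernels as $\sum_jv_j\cdot\nabla_{x_j}$.

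Let $Q=\frac12\sqrt{Wb}\,\Delta$, acting on functions of $(z,z')$. The Mecke formula gives $-S=B^*B$, where $B=B_1+B_2$ takes values in $L^2(\mu\otimes\mu;L^2)$ and
$$B_1u=Q(\partial_zu+\partial_{z'}u),\qquad B_2u=Q\,\partial_z\partial_{z'}u .$$
Thus the component of degree $n$ of $Bu$ is
$$(Bu)_n=B_1u_{n+1}+B_2u_{n+2}.\tag{2.2}$$

Let $\mathcal D$ be the set of functions of finite degree in the domain of $A$. It is a core for $\mathcal L$. Indeed, $\mathcal L$ conserves the number of particles $N$, and $\|Su\|\le C\|N^2u\|$. Moreover $N^2$ and $\mathcal N^2$ have the same domain, since $N-\mathcal N-\ell^d$ is the sum of $\int\partial_z\,\mu(dz)$ and its adjoint. So, if $u$ is in the domain of $A$ and is supported where $N$ is bounded, its truncations in the degree converge in the graph norms of $A$ and $S$.

*Local kernels and currents*

A *local kernel* is a finite sequence $g=(g_n)_{n\ge1}$ of symmetric, translation invariant kernels in infinite volume. We require that they vanish when the positions have diameter larger than some range, and that they are square integrable when one position is fixed. We write $(g,g')$ and $|g|$ for the scalar product and the norm per unit volume. For $k\in(2\pi/\ell)\mathbb Z^d$ and $\ell$ large we set
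$$g^k=\ell^{-d/2}\sum_nI_n(e^{ik\cdot\bar x}g_n),$$
where $\bar x$ is the barycenter of the positions. Then $\|g^k\|=|g|$. The same notation is used for kernels $\psi$ with two additional arguments $z,z'$.

The operators $A$, $B$ and $B^*$ act on local kernels. If $T$ is one of them (and $g$ is regular when $T=A$), then
$$T(g^k)=(Tg+O(k))^k.\tag{2.3}$$
Here $O(k)$ denotes a local kernel of bounded degree and range whose norm is at most $C_g|k|$.

Let $\mathcal I$ be the span of the orthonormal functions $1$, $v_1,\dots,v_d$, $\tau=(|v|^2-d)/\sqrt{2d}$ and $s$. Let $\pi$ be the projection on $\mathcal I$ in $L^2(Mdv\,ds)$, and let $\pi_0$ be the average over $v$. For $a\in\mathcal I$, the function $a^k$ is a Fourier mode of a conserved field. For $\kappa\in\mathbb R^d$ define the Euler matrix and the kinetic and collisional currents by
$$E_\kappa a=\pi(\kappa\cdot v\,a),\qquad\varphi_a=(1-\pi)(\kappa\cdot v\,a),\qquad j_a=Q\big[\tfrac12\kappa\cdot y\,(a(z)-a(z'))\big].$$
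The total currents of the process and of its time reversal are
$$J_a=\varphi_a-B^*j_a,\qquad J_a^\dagger=\varphi_a+B^*j_a .$$
Since $Q(a(z)+a(z'))=0$, for $k=\varepsilon\kappa$ we have
$$A(a^k)=i\varepsilon(E_\kappa a+\varphi_a)^k,\qquad B(a^k)=i\varepsilon(j_a+O(\varepsilon))^k,\qquad\mathcal L(a^k)=i\varepsilon(E_\kappa a+J_a+O(\varepsilon))^k.\tag{2.4}$$

*Decomposition of the currents*

Let $m(k)=\min(1,|k|)$, regarded as a Fourier multiplier in $x$. Let $\mathsf y=1-\pi+m^2+\lambda$, and let $\mathsf Y$ act on kernels as $\sum_j\mathsf y_j$. We define
$$\|u\|_{\pm Y}^2=\langle u,\mathsf Y^{\pm1}u\rangle,\qquad\mathcal E(u)=\lambda\|u\|^2+\|Bu\|^2,\qquad\|u\|_+^2=\mathcal E(u)+\|(\mathcal N+1)^{-1}u\|_Y^2 .$$
Let $\|\cdot\|_-$ be the norm dual to $\|\cdot\|_+$. Clearly
$$\|f+B^*\psi\|_-\le\|(\mathcal N+1)f\|_{-Y}+\|\psi\|,\qquad\|f\|_-\le\lambda^{-1/2}\|f\|.\tag{2.5}$$
For local kernels, $|\cdot|_{\pm Y}$ denotes the same norms per unit volume, in infinite volume and with $\lambda=0$.

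Let $\mathcal R$ be the space of real local kernels $r$ with $\pi r_1=0$. It contains $J_a$ and every local kernel $B^*\psi$. Let $\mathcal G\subset\mathcal R$ consist of the $g$ such that $g_1$ is the image under $1-\pi$ of a smooth compactly supported function, and the other $g_n$ are smooth with compact support in the velocities.

**Theorem 2.1.** *Let $r\in\mathcal R$ and $\delta>0$.*

*(i) There are $g\in\mathcal G$, $r'\in\mathcal R$ and a local kernel $\psi$ such that*
$$r+\mathcal Lg=r'+B^*\psi,\qquad|(\mathcal N+1)r'|_{-Y}+|\psi|\le\delta .$$

*(ii) There are $g,g'\in\mathcal G$ such that $|(\mathcal N+1)^{3/2}(r+\mathcal Lg+\mathcal L^*g')|_{-Y}\le\delta$.*

The proof is in Section 5. To use this on the torus, let $\mathcal Pu=\pi u_1$ be the projection on the conserved fields. By Lemma A.1, $\mathcal P$ is bounded for $\|\cdot\|_+$, hence also for $\|\cdot\|_-$. Lemma A.3, (2.3) and (2.5) then give, for $|k|\le C\varepsilon$ and $g$ as in (i),
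$$\|(1-\mathcal P)(O(\varepsilon))^k\|_-\to0,\qquad\limsup_{\varepsilon\to0}\|(r+\mathcal Lg)^k\|_-\le C\delta .\tag{2.6}$$
The constant $C$ in the second bound does not depend on $\delta$.

## 3. Fluctuation field and results.

Put $\gamma=1+2/d$ and $c=\sqrt\gamma$. For $\kappa\ne0$, let $\hat\kappa=\kappa/|\kappa|,e_2,\dots,e_d$ be an orthonormal basis of $\mathbb R^d$. The transport coefficients are defined by the Green-Kubo formula.

**Theorem 3.1.** *For real $a,a'\in\mathcal I$ the limit*
$$D_\kappa(a',a)=(j_{a'},j_a)+\lim_{\varepsilon\to0}\big\langle(J^\dagger_{a'})^0,(\lambda-\mathcal L)^{-1}J_a^0\big\rangle$$
*exists. In the basis $1,\ \hat\kappa\cdot v,\ e_2\cdot v,\dots,e_d\cdot v,\ \tau,\ s$ it has the form*
$$D_\kappa=|\kappa|^2\,{\rm diag}(0,\nu_L,\nu,\dots,\nu,\gamma D_T,D_s),\qquad\nu_L,\nu,D_T,D_s\in(0,\infty).$$

Let $p=(1+\sqrt{2/d}\,\tau)/c$. The sound modes $(p\pm\hat\kappa\cdot v)/\sqrt2$ are eigenvectors of $E_\kappa$ with eigenvalues $\pm c|\kappa|$. The kernel of $E_\kappa$ is spanned by the shear modes $e_i\cdot v$, the heat mode $(\tau-\sqrt{2/d})/c$ and the color mode $s$. Let $N_\kappa$ be the orthogonal projection of $D_\kappa$ on the matrices commuting with $E_\kappa$. It is diagonal in this eigenbasis. On the sound, shear, heat and color modes its entries are $|\kappa|^2$ times
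$$\Gamma=\tfrac12\big(\nu_L+(\gamma-1)D_T\big),\qquad\nu,\qquad D_T,\qquad D_s .$$

Choose $k=k_\varepsilon\in(2\pi/\ell)\mathbb Z^d$ with $\kappa_\varepsilon=k/\varepsilon\to\kappa\neq0$. Following [BEM], we define the fluctuation field by
$$\xi^\varepsilon_\kappa(t,a)=\big(e^{-itE_{\kappa_\varepsilon}/\varepsilon}a\big)^k(\omega_{t/\varepsilon^2}).$$

**Theorem 3.2.** *The process $\xi^\varepsilon_\kappa$ converges in law in $D([0,T],\mathbb C^{d+3})$ to the stationary solution of*
$$d\xi=-N_\kappa\xi\,dt+\sqrt{2N_\kappa}\,d\mathcal W,$$
*where $\mathcal W$ is a standard complex Brownian motion. For finitely many $\kappa$, distinct up to sign, the convergence is joint and the limits are independent. Moreover, uniformly for $0\le t\le T\varepsilon^{-2}$, the density correlation $\mathbb E[\overline{1^k(\omega_0)}\,1^k(\omega_t)]$ differs from (1.1) by $o(1)$.*

Let $X(t)=\int_0^tv_0(t')\,dt'$ be the displacement of the tagged particle.

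**Theorem 3.3.** *The process $\varepsilon X(t/\varepsilon^2)$ converges in law in $C([0,T],\mathbb R^d)$ to a Brownian motion with covariance $2D_st\,{\rm Id}$.*

The only condition on the volume is $\ell\ge\varepsilon^{-2}$. In particular, $\ell$ may tend to infinity arbitrarily fast.

All these results depend on the following estimate, which is uniform in the frequency $\theta$.

**Theorem 3.4 (Boltzmann-Gibbs principle).** *For $f\in L^2$ and $\theta\in\mathbb R$,*
$$\|(\lambda+i\theta-\mathcal L)^{-1}f\|_+\le C\|f\|_- ,\tag{3.1}$$
$$\sup_{t\le T}\mathbb E\Big|\varepsilon\int_0^{t/\varepsilon^2}e^{-i\theta t'}f(\omega_{t'})\,dt'\Big|^2\le C_T\|f\|_-^2 .\tag{3.2}$$

## 4. Limiting distribution of the fluctuation field and of the tagged particle.

In this section we assume Theorems 2.1 and 3.4 and the tightness given by Theorem 5.3. Fix $\delta>0$ and apply Theorem 2.1(i) to the currents of a basis. We obtain correctors $g_a\in\mathcal G$, bilinear in $(\kappa,a)$, such that
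$$\rho_a=J_a+\mathcal Lg_a=\varphi_a+Ag_a-B^*(j_a+Bg_a)$$
satisfies $\limsup\|\rho_a^k\|_-\le C\delta$. Put
$$D^\delta(a',a)=(j_{a'},j_a+Bg_a)+(\varphi_{a'},g_a)=(j_{a'},j_a)+(J^\dagger_{a'},g_a).$$

*The transport coefficients*

We have
$$(\lambda-\mathcal L)^{-1}J_a^0-g_a^0=(\lambda-\mathcal L)^{-1}(\rho_a^0-\lambda g_a^0).$$
By (2.5), $\|\lambda g_a^0\|_-\to0$, and $J_a^0$ and $(J_a^\dagger)^0$ are bounded in $\|\cdot\|_-$. So (3.1) shows that every limit point of the expression in Theorem 3.1 is within $C\delta$ of $D^\delta(a',a)$. Hence the limit exists and equals $\lim_{\delta\to0}D^\delta$, for any choice of the correctors.

Orthogonal transformations and the color flip map correctors to correctors, so $D_\kappa$ is covariant under them. It is also quadratic in $\kappa$. The reflections in the directions $e_i$, the map $-{\rm Id}$ and the color flip therefore make all off-diagonal entries vanish, except possibly those involving the function $1$. These vanish too, as does $D_\kappa(1,1)$, because $\varphi_1=j_1=0$. This gives the stated form.

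By (3.1), $\limsup\|g_a^0\|_+\le C$, so $|(g_a,\rho_a)|\le C\delta$. Since $(g_a,Ag_a)=0$, we have
$$D^\delta(a,a)=|j_a+Bg_a|^2+(g_a,\rho_a).$$
By polarization,
$$\lim_{\delta\to0}(j_{a'}+Bg_{a'},\,j_a+Bg_a)=D_\kappa(a',a).\tag{4.1}$$

Finally, $A$ vanishes on local kernels of degree one. Hence
$$|\varphi_a|^2=(B\varphi_a,j_a+Bg_a)+(\varphi_a,\rho_a).$$
Letting $\delta\to0$ gives $|\varphi_a|^4\le|B\varphi_a|^2D_\kappa(a,a)$. Since $\varphi_a\ne0$ for every basis element other than $1$, Theorem 3.1 is proved.

*The martingale decomposition*

Let $a_\alpha$ be the eigenbasis of $E_{\kappa_\varepsilon}$, chosen to converge with $\varepsilon$, and let $\theta_\alpha$ be the eigenvalues. Then
$$\xi_\alpha(t):=\xi^\varepsilon_\kappa(t,a_\alpha)=e^{-i\theta_\alpha t/\varepsilon}a_\alpha^k(\omega_{t/\varepsilon^2}).$$
We modify the field by setting $F_\alpha=a_\alpha^k+i\varepsilon g_\alpha^k$, where $g_\alpha=g_{a_\alpha}$, and similarly for the other subscripts. By (2.3) and (2.4),
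$$(1-\mathcal P)\mathcal LF_\alpha=i\varepsilon(1-\mathcal P)(\rho_\alpha+O(\varepsilon))^k.$$
The conserved part is computed by duality. Using $\pi (g_\alpha)_1=0$,
$$\langle a_\beta^k,\mathcal LF_\alpha\rangle=-\langle A(a_\beta^k),F_\alpha\rangle-\langle B(a_\beta^k),BF_\alpha\rangle=i\varepsilon\theta_\alpha\mathbf 1_{\alpha=\beta}-\varepsilon^2D^\delta(a_\beta,a_\alpha)+O(\varepsilon^3).$$

Let $M_\alpha$ be the Dynkin martingale of $e^{-i\theta_\alpha t/\varepsilon}F_\alpha(\omega_{t/\varepsilon^2})$. The derivative of the exponential cancels the Euler term and leaves the term $\theta_\alpha g_\alpha^k$. Therefore
$$\xi_\alpha(t)=\xi_\alpha(0)-\sum_\beta D_\kappa(a_\beta,a_\alpha)\int_0^te^{i(\theta_\beta-\theta_\alpha)t'/\varepsilon}\xi_\beta(t')\,dt'+M_\alpha(t)+\mathcal Z_\alpha(t).\tag{4.2}$$
The remainder $\mathcal Z_\alpha$ has three parts:

- the boundary values of $\varepsilon g_\alpha^k$;
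- the error made in replacing $D^\delta+O(\varepsilon)$ by $D_\kappa$;
- an integral of the form (3.2), with $\theta=\varepsilon\theta_\alpha$ and $f=i(1-\mathcal P)(\rho_\alpha+O(\varepsilon))^k$.

By (2.6) and (3.2), $\limsup_\varepsilon\sup_{t\le T}\|\mathcal Z_\alpha(t)\|\le C_T\delta$.

The change of $F_\alpha$ in a collision is $\varepsilon\ell^{-d/2}$ times a local variable with bounded moments. So the expected sum of the fourth powers of the jumps of $M_\alpha$ is $O(\varepsilon^2\ell^{-d})$. The predictable bracket of $\overline{M_\beta}$ and $M_\alpha$ has time derivative
$$e^{i(\theta_\beta-\theta_\alpha)t/\varepsilon}\,\varepsilon^{-2}\sum_{i<j}(Wb)_{ij}\,\overline{\Delta_{ij}F_\beta}\,\Delta_{ij}F_\alpha .$$
Apart from the exponential, this is a spatial average of local functions of a Poisson process. Its variance is $O(\ell^{-d})$, and its mean is
$$2\varepsilon^{-2}\langle BF_\beta,BF_\alpha\rangle=2(j_\beta+Bg_\beta,\,j_\alpha+Bg_\alpha)+O(\varepsilon).$$
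The bracket of $M_\beta$ and $M_\alpha$, and the brackets between different wave vectors, have mean zero by translation invariance and the same bound on the variance.

Now let $\delta=\delta(\varepsilon)$ tend to zero so slowly that all the errors above vanish. The oscillating brackets tend to zero, and the others are given by (4.1). By the martingale central limit theorem [JS], $(M_\alpha)$ converges to $\sqrt{2N_\kappa}\,\mathcal W$. The initial field converges to a standard complex Gaussian vector by the central limit theorem for Poisson integrals. The limit martingale has a deterministic bracket in the joint filtration, so it is independent of this vector.

Equation (4.2) implies $\|\xi_\alpha(t)-\xi_\alpha(t')\|\le C|t-t'|^{1/2}+o(1)$. By Lemma A.4, the terms of (4.2) with $\theta_\beta\ne\theta_\alpha$ tend to zero. The remaining terms form the matrix $N_\kappa$, whose diagonal entries we call $N_\alpha$. Solving the resulting linear equation, we get
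$$\xi_\alpha(t)=e^{-N_\alpha t}\xi_\alpha(0)+\int_0^te^{-N_\alpha(t-t')}dM_\alpha(t')+o(1)\tag{4.3}$$
in $L^2$, uniformly for $t\le T$. This identifies the finite dimensional distributions, and tightness gives the convergence in Theorem 3.2.

The stochastic integral in (4.3) is orthogonal to the initial field. The function $1$ has squared component $1/(2\gamma)$ on each sound mode and $(\gamma-1)/\gamma$ on the heat mode. This gives (1.1).

*The tagged particle*

Apply (4.3) to the color mode, for which $\theta_\alpha=0$, and condition on $\omega_0$. We get
$$\big\|\mathbb E[s^k(\omega_{t/\varepsilon^2})\,|\,\omega_0]-e^{-D_s|\kappa|^2t}s^k(\omega_0)\big\|\to0 .$$
Under the isometry (2.1) this says that, for the tagged gas,
$$\mathbb E\big[e^{ik\cdot X(t/\varepsilon^2)}\,\big|\,z_0(0),\omega_0\big]\to e^{-D_s|\kappa|^2t}\quad\text{in }L^2 .$$
By tightness we may replace $k$ by $\varepsilon\kappa$, and $\kappa\ne0$ is arbitrary. The Markov property and stationarity then show that the increments of $\varepsilon X(t/\varepsilon^2)$ converge to independent Gaussian vectors with the required covariance. This proves Theorem 3.3.

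## 5. The Boltzmann-Gibbs principle.

Let $q(y,w)=\min(1,|w|)\mathbf 1_{|y|\le R}$, and define the contact norm
$$\|u\|_Z^2=\iint q\,\|\partial_z\partial_{z'}u\|^2\mu(dz)\mu(dz').$$
The function $q$ is invariant under collisions and $Wb\le Cq$. Hence $\|QF\|\le C\|q^{1/2}F\|$. Together with Lemma A.1, this gives
$$\|B_1u\|\le C\|u\|_Y,\qquad\|B_2u\|\le C\|u\|_Z.\tag{5.1}$$
In this section the constants do not depend on the degree, unless this is indicated.

We first write $q$ as a derivative along the free flight. Put
$$\Phi(z,z')=\int_0^{1/\lambda}(1-\lambda t)\,q(y-tw,w)\,dt .$$
During the time $1/\lambda\le\ell$, the point $y-tw$ visits the ball of radius $R$ at most $C(1+|w|)$ times. Each visit lasts at most $2R/|w|$. Hence $\int_0^{1/\lambda}q(y-tw,w)\,dt\le C$, and an integration by parts gives
$$0\le\Phi\le C,\qquad w\cdot\nabla_y\Phi\ge q-C\lambda.\tag{5.2}$$
Let $\mathcal M_2$ be the multiplication of kernels by $\sum_{i<j}\Phi(z_i,z_j)$.

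The collisions do not see the density and color modes, so we need a second operator. Let $\mathsf h$ be the self-adjoint one-particle operator with symbol $i(1+|k|^2)^{-1}[\pi_0,k\cdot v]$. The norm of this symbol is at most $m(k)$. Since $\pi_0(k\cdot v)^2\pi_0=|k|^2\pi_0$ and $\pi_0(k\cdot v)\pi_0=0$,
$$[ik\cdot v,\mathsf h]=\frac{(k\cdot v)^2\pi_0+\pi_0(k\cdot v)^2-2(k\cdot v)\pi_0(k\cdot v)}{1+|k|^2}\ge\tfrac12m^2\pi_0-Cm^2(1-\pi_0).\tag{5.3}$$
Let $\mathcal M_1$ act on kernels as $\sum_j\mathsf h_j$. For a small constant $\eta>0$ and $p=2,3$, put
$$\mathcal M=\mathcal M_2+\eta\mathcal M_1,\qquad K_p=(\mathcal N+1)^{-p}\mathcal M,\qquad X_p(u)=\sum_n\frac{\|u_n\|_Y^2+\|u_n\|_Z^2}{(n+1)^p}.$$
The operators $K_p$ are bounded and self-adjoint. They preserve $\mathcal D$, because $[A,\mathcal M]$ is bounded on each chaos.

**Lemma 5.1.** *If $\eta$ is small enough, then for $u\in\mathcal D$ and $p=2,3$,*
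$$\langle u,[A,K_p]u\rangle\ge c_0X_p(u)-C\mathcal E(u),\tag{5.4}$$
$$\|BK_pu\|^2\le C(\mathcal E(u)+X_p(u)),\tag{5.5}$$
$$\|K_2u\|_+^2\le C(\mathcal E(u)+X_2(u)),\qquad\|K_3u\|^2\le CX_3(u).\tag{5.6}$$

*Proof.* By (5.2),
$$\langle u_n,[A,\mathcal M_2]u_n\rangle\ge\tfrac12\|u_n\|_Z^2-C\lambda n^2\|u_n\|^2 .$$
By (5.3) and Lemma A.1,
$$\langle u_n,[A,\mathcal M_1]u_n\rangle\ge\tfrac12\|u_n\|_Y^2-C\|B_1u_n\|^2-\lambda n\|u_n\|^2 .$$
By (2.2) and (5.1),
$$\|B_1u_n\|^2\le2\|(Bu)_{n-1}\|^2+C\|u_{n+1}\|_Z^2 .$$
Sum with the weights $(n+1)^{-p}$, and choose $\eta$ so small that the last term is absorbed. This proves (5.4).

For the upper bounds, note first that $\|\mathcal Mu_n\|\le Cn^2\|u_n\|$. Apply Lemma A.2 in the variable $z$, for fixed $z'$. It gives
$$2\langle u_n,\mathcal M_2u_n\rangle=\iint\Phi\,\|\partial_z\partial_{z'}u_n\|^2\,d\mu\, d\mu\le C\int\|\partial_{z'}u_n\|_Y^2\,\mu(dz')\le Cn\|u_n\|_Y^2.\tag{5.7}$$
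Since $0\le\mathcal M_2\le Cn^2$, it follows that $\|\mathcal M_2u_n\|^2\le Cn^3\|u_n\|_Y^2$. Also $\|\mathcal M_1u_n\|^2\le n\|u_n\|_Y^2$. This proves the second bound in (5.6).

Let $\Phi_z$ be the multiplication of kernels by $\sum_j\Phi(z,z_j)$, so that $0\le\Phi_z\le Cn$. Let $\mathsf h_z$ denote $\mathsf h$ acting in the variable $z$. Then
$$[\partial_z,\mathcal M]=(\Phi_z+\eta\mathsf h_z)\partial_z,$$
$$[\partial_z\partial_{z'},\mathcal M]=\big(\Phi_z+\Phi_{z'}+\Phi(z,z')+\eta\mathsf h_z+\eta\mathsf h_{z'}\big)\partial_z\partial_{z'}.$$
Using $\Phi_z^2\le Cn\Phi_z$, (5.7) and the bound on $\mathsf h$, we find
$$\int\|[\partial_z,\mathcal M]u_n\|^2\mu(dz)\le Cn^2\|u_n\|_Y^2.\tag{5.8}$$
Using $\Phi_z\le Cn$ and $q\le1$, we find
$$\iint q\,\|[\partial_z\partial_{z'},\mathcal M]u_n\|^2d\mu\,d\mu\le Cn^2\|u_n\|_Z^2+Cn\|u_n\|_Y^2 .$$
Therefore, for $i=1,2$,
$$\|[B_i,\mathcal M]u_n\|\le Cn(\|u_n\|_Y+\|u_n\|_Z).$$

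By (2.2),
$$\begin{aligned}(BK_pu)_n={}&(n+3)^{-p}\mathcal M(Bu)_n+\big((n+2)^{-p}-(n+3)^{-p}\big)\mathcal MB_1u_{n+1}\\&+(n+2)^{-p}[B_1,\mathcal M]u_{n+1}+(n+3)^{-p}[B_2,\mathcal M]u_{n+2}.\end{aligned}$$
The first term has norm at most $C\|(Bu)_n\|$. The other three are bounded by $C(n+1)^{1-p}$ times the $Y$ and $Z$ norms of $u_{n+1}$ and $u_{n+2}$. Since $2p-2\ge p$, (5.5) follows.

Finally, $\|u\|_Y$ is the norm of $\mathsf y_z^{1/2}\partial_zu$ in $L^2(\mu;L^2)$, and $\mathsf y\le3$. So (5.8) gives $\|\mathcal Mu_n\|_Y\le Cn^2\|u_n\|_Y$. With (5.5), this proves the first bound in (5.6). $\square$

*Proof of Theorem 3.4.* Let $u\in\mathcal D$ and $f=(\lambda+i\theta-\mathcal L)u$. Then
$$\mathcal E(u)={\rm Re}\langle u,f\rangle\le\|u\|_+\|f\|_- .$$
The identity (1.2) holds with $K=K_2$ and $Z=[A,K_2]$; the term $i\theta$ drops out because $K_2$ is self-adjoint. By Lemma 5.1,
$$c_0X_2\le C\mathcal E+2\|K_2u\|_+\big(\|f\|_-+\mathcal E^{1/2}\big)\le C\mathcal E+C(\mathcal E+X_2)^{1/2}\big(\|f\|_-+\mathcal E^{1/2}\big).$$
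Hence $X_2\le C(\mathcal E+\|f\|_-^2)$, and
$$\|u\|_+^2\le\mathcal E+X_2\le C\|u\|_+\|f\|_-+C\|f\|_-^2 .$$
This is (3.1) for $u\in\mathcal D$. It extends to the whole domain by (2.5), since $\mathcal D$ is a core.

Let $\varrho$ be the spectral measure of the stationary process $f(\omega_t)$. For $t\le T/\lambda$ we have
$$\Big|\int_0^te^{i(x-\theta)t'}dt'\Big|^2\le\frac{C_T}{\lambda^2+(x-\theta)^2}.$$
So the left side of (3.2) is at most
$$C_T\int\frac{\lambda\,\varrho(dx)}{\lambda^2+(x-\theta)^2}=C_T\,{\rm Re}\langle f,(\lambda+i\theta-\mathcal L)^{-1}f\rangle\le C_T\|f\|_-^2.\qquad\square$$

*Existence of the correctors*

We now work with translation invariant kernels in infinite volume. The Fourier transform $\hat g_n$ is a function on the hyperplane $k_1+\dots+k_n=0$, with values in the $L^2$ space of velocities and colors. On it, $A$ is the multiplication by $i\sum_jk_j\cdot v_j$.

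Let $Y_n$ be the weighted $L^2$ space with norm $|\cdot|_Y$; for $n=1$ we restrict to $\mathcal I^\perp$. For $n\ge2$ the weight is at least $\min(1,\sum|k_j|^2)$. The inverse of this function is locally integrable because $d\ge3$. Hence the elements of $Y_n$ are locally integrable in $k$, and the dual space $Y_n^*$ contains the local kernels.

By Lemma A.1, $|B_1u_n|\le C|u_n|_Y$. Splitting the frequencies at $|k|=1$ gives $\int_{|y|\le R}|G|^2dy\le C\|mG\|^2$ on $\mathbb R^d$, and so $|B_2u_n|\le C_n|u_n|_Y$. Thus $B$ is defined on each $Y_n$.

*Proof of Theorem 2.1.* (i) Consider on $\mathcal R$ the seminorm
$$|r|_*=\inf_\psi\big\{|(\mathcal N+1)(r-B^*\psi)|_{-Y}+|\psi|\big\}.$$
By the Hahn-Banach theorem, it is enough to show that a linear functional which is bounded by $|\cdot|_*$ and vanishes on $\mathcal L\mathcal G$ is zero. Taking $\psi=0$, we see that such a functional is $r\mapsto(u,r)$, with $u_n\in Y_n$. Testing it also on $r=B^*\psi$, we obtain
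$$\sum_n(n+1)^{-2}|u_n|_Y^2\le1,\qquad|Bu|\le1.\tag{5.9}$$
Moreover, $(u_n,Ag)=(Bu,Bg)$ for every $g\in\mathcal G$ of degree $n$.

The right side of this identity is continuous on $Y_n$, so it equals $(h_n,g)$ for some $h_n\in Y_n^*$. The identity then says that
$$\hat h_n=-i\Big(\sum_jk_j\cdot v_j\Big)\hat u_n\tag{5.10}$$
as distributions, and hence almost everywhere. So the integrable function $\overline{\hat h_n}\,\hat u_n$ is purely imaginary. It follows that
$$(Bu,Bu_n)={\rm Re}\,(h_n,u_n)=0\qquad\text{for every }n.$$

For an integer $H$, multiply by $\sigma(n)=\min(1,(2-n/H)_+)$ and sum over $n$. By (2.2),
$$\sum_n\sigma(n+2)|(Bu)_n|^2=\sum_n\big(\sigma(n+2)-\sigma(n+1)\big)\big((Bu)_n,B_1u_{n+1}\big).$$
The right side is at most
$$C\sum_{H-1\le n\le2H}|(Bu)_n|\,\frac{|u_{n+1}|_Y}{n+2}.$$
By (5.9) this is the tail of a convergent series. Letting $H\to\infty$, we get $Bu=0$.

Then $h_n=0$ for all $n$. For $n\geq2$ the multiplier in (5.10) is almost everywhere nonzero, so $u_n=0$. Hence $B_1u_1=0$, and $u_1=0$ by Lemma A.1.

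(ii) A functional which is continuous for the norm in (ii) is again given by a sequence $u_n\in Y_n$. If it vanishes on $\mathcal L\mathcal G+\mathcal L^*\mathcal G$, it vanishes on both $A\mathcal G$ and $S\mathcal G$. The first fact gives $u_n=0$ for $n\ge2$, as above. The second then gives $B_1u_1=0$, so $u=0$. $\square$

*Tightness*

For tightness we need the supremum over time inside the expectation. This costs a higher power of the degree.

**Lemma 5.2.** *Let $f$ have finite degree and mean zero, and put $\Lambda=\|(\mathcal N+1)^{3/2}f\|_{-Y}$. Then, for all $\theta\in\mathbb R$,*
$$\mathbb E\sup_{t\le T}\Big|\varepsilon\int_0^{t/\varepsilon^2}e^{-i\theta t'}f(\omega_{t'})\,dt'\Big|^2\le C_T\Lambda^2 .$$
*If $f$ is linear in the colors, the same bound holds for $\check f$ along the tagged gas.*

*Proof.* Put $A'=A-i\theta$. For $u\in\mathcal D$ we have $\langle u,[A,K_3]u\rangle=-2\,{\rm Re}\langle K_3u,A'u\rangle$. By Lemma 5.1, $\|(1-S)^{1/2}K_3u\|^2\le C(\mathcal E+X_3)$, and therefore
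$$X_3(u)\le C\big(\mathcal E(u)+\|(1-S)^{-1/2}A'u\|^2\big).$$
Also $|\langle f,u\rangle|\le\Lambda X_3(u)^{1/2}$. By the Riesz theorem, there are $h$ and $g$ such that
$$f=(\lambda-S)h+A'g,\qquad\mathcal E(h)+\|g\|^2+\|Bg\|^2\le C\Lambda^2.\tag{5.11}$$
The equation holds first when tested on $\mathcal D$. By the approximation described in Section 2, it holds on each sector of fixed particle number. There $S$ is bounded, so $g$ is in the domain of $A$.

Let $\Xi^h_t$ be the sum, over the collision times $t'\le t$, of $e^{-i\theta t'}$ times the jump of $h$. Let $V^h_t=\int_0^te^{-i\theta t'}Sh(\omega_{t'})\,dt'$. Then $\Xi^h-V^h$ is a martingale of variance $2t\|Bh\|^2$. The time-reversed process has generator $-A+S$ and opposite jumps, so the increments of $\Xi^h+V^h$ form a backward martingale of the same variance. By Doob's inequality,
$$\mathbb E\sup_{t\le t_0}\big(|\Xi^h_t|^2+|V^h_t|^2\big)\le Ct_0\|Bh\|^2,$$
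and likewise for $g$. By (5.11),
$$\int_0^te^{-i\theta t'}f\,dt'=\lambda\int_0^te^{-i\theta t'}h\,dt'-V_t^h-\Xi^g_t+e^{-i\theta t}g(\omega_t)-g(\omega_0).$$

First use this identity on $[0,1]$. Since $\|f\|\le C\Lambda$, it gives $\mathbb E\sup_{t\le1}|g(\omega_t)|^2\le C\Lambda^2$. By stationarity, $\mathbb E\sup_{t\le T/\lambda}|g(\omega_t)|^2\le C_T\Lambda^2/\lambda$. Now the same identity on $[0,T/\lambda]$ proves the lemma.

The projection on the functions linear in the colors commutes with $A$ and $S$. If $f$ is such a function, we project (5.11), transfer it to the tagged gas by (2.1), and repeat the argument. $\square$

**Theorem 5.3.** *The processes $\xi^\varepsilon_\kappa$ and $\varepsilon X(t/\varepsilon^2)$ are tight, and their limit points are continuous.*

*Proof.* For a local kernel $r$, put
$$\mathcal J[r](t)=\varepsilon\int_0^{t/\varepsilon^2}e^{-i\varepsilon\theta_\alpha t'}r^k(\omega_{t'})\,dt'.$$
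By (2.4), $\xi_\alpha-\xi_\alpha(0)$ is the sum of a martingale and of $i\mathcal J[J_\alpha+O(\varepsilon)]$. The process $\mathcal J[O(\varepsilon)]$ is tight, since its time derivative is bounded in $L^2$.

For $g\in\mathcal G$, Dynkin's formula writes $\mathcal J[\mathcal Lg]$ as the sum of a martingale, a term $\mathcal J[O(\varepsilon)]$ and the boundary values of $\varepsilon g^k$. The martingales here have brackets whose derivatives are bounded in $L^2$, and their jumps tend to zero. So they are tight with continuous limits ([JS], VI.4.13).

Dynkin's formula and Burkholder's inequality give $\mathbb E\sup_{t\le1}|g^k(\omega_t)|^4\le C_g$. Hence
$$\mathbb E\sup_{t\le T/\varepsilon^2}|\varepsilon g^k(\omega_t)|^4=O(\varepsilon^2).$$
Thus $\mathcal J[\mathcal Lg]$ is tight with continuous limits. By time reversal, so is $\mathcal J[\mathcal L^*g']$.

By Theorem 2.1(ii), Lemma A.3 and Lemma 5.2, sums of these two processes approximate $\mathcal J[J_\alpha]$ to any accuracy, uniformly in time. This proves the claim for $\xi^\varepsilon_\kappa$.

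For the tagged particle take $k=0$, $\theta_\alpha=0$ and $r=J_s=s\,\kappa\cdot v$, which corresponds under (2.1) to $\kappa\cdot v_0$. We may take $g$ and $g'$ linear in the colors, since this projection also commutes with $\mathcal N$ and $\mathsf Y$ and preserves $\mathcal G$. They then correspond to local functions of the gas seen from the tagged particle, with bounded moments. The same argument applies to the tagged gas. $\square$

## Appendix

**Lemma A.1.** *For $h\in L^2(Mdv\,ds)$ and $k\in\mathbb R^d$, the squared norm per unit volume of $Q\big(e^{ik\cdot x}h(v,s)+e^{ik\cdot x'}h(v',s')\big)$ is bounded above and below by positive constants times*
$$\|(1-\pi)h\|^2+m(k)^2\|(\pi-\pi_0)h\|^2 .$$
*By Plancherel's formula, the corresponding bounds hold for all one-particle functions with values in a Hilbert space.*

*Proof.* The parts of $h$ which are even and odd in $s$ contribute separately. Suppose first that $h=h(v)$. For a unit vector $e$ and $\hat y=e$, put
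$$\mathfrak e_\pm(e)=\iint b\,|\Delta(h(v)\pm h(v'))|^2M(v)M(v')\,dv\,dv'\le C\|h\|^2 .$$
The collision commutes with the exchange of $v$ and $v'$, so there is no cross term between the two signs. The squared norm is therefore
$$\int_{S^{d-1}}\big(\alpha(k\cdot e)\,\mathfrak e_+(e)+\beta(k\cdot e)\,\mathfrak e_-(e)\big)\,de,$$
where $\alpha(t)$ and $\beta(t)$ are the integrals of $\cos^2(rt/2)$ and $\sin^2(rt/2)$ against $\frac14W(r)r^{d-1}dr$. By continuity and the Riemann-Lebesgue lemma, $\alpha\asymp1$ and $\beta\asymp\min(1,t^2)$. Since $\mathfrak e_+$ vanishes on $\mathcal I$ and $\mathfrak e_-$ on constants, the upper bound follows.

For the lower bound we use [BM], Theorem 1.1. It states in particular that the linearized Boltzmann operator has a spectral gap in $L^2(M)$ if its kernel is isotropic in the outgoing direction $\sigma=w_*/|w_*|$ and is bounded below for large $|w|$. With $\hat w=w/|w|$, the measure $d\sigma$ is proportional to $|\hat w\cdot e|^{d-2}de$, and $b\ge|\hat w\cdot e|^{d-2}\min(|w|,b_0)$. Hence
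$$\int\mathfrak e_+(e)\,de\ge c_0\|(1-\pi)h\|^2 .$$
For $h=U\cdot v+\Theta|v|^2$ we have
$$\Delta(h(v)-h(v'))=-2(w\cdot e)\big(U\cdot e+\Theta(v+v')\cdot e\big),$$
so $\mathfrak e_-(e)$ is a positive constant times $|U\cdot e|^2+2|\Theta|^2$. Since $\beta(k\cdot e)\ge c_0m(k)^2(\hat k\cdot e)^2$, for general $h$ the second term is at least
$$m(k)^2\big(c_0\|(\pi-\pi_0)h\|^2-C\|(1-\pi)h\|^2\big).$$
A suitable combination of the two estimates gives the lower bound.

If $h=s\,h_1(v)$, averaging over the colors gives the same expression for $h_1$, with $\alpha$ and $\beta$ replaced by a positive constant. It is therefore comparable to $\|(1-\pi_0)h_1\|^2=\|(1-\pi)h\|^2$. $\square$

**Lemma A.2.** *For every $z'$ and every Hilbert space valued $G\in L^2(\mu)$,*
$$\int\Phi(z,z')\,|G(z)|^2\mu(dz)\le C\langle G,\mathsf yG\rangle .$$

*Proof.* Since $\Phi\le C$, the part $(1-\pi)G$ is harmless. So we may take $G=F(x)a(v,s)$, with $a$ in the basis of $\mathcal I$. The left side is then at most $C\int_0^{1/\lambda}dt\int p_t|F|^2dx$, where
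$$p_t(x)=\int\mathbf 1\{|x-x'-t(v-v')|\le R\}\,e^{-|v|^2/4}dv .$$
For $t\le\ell$ we have $\|p_t\|_1\le C$ and $\|p_t\|_\infty\le C(1+t)^{-d}$, uniformly in $z'$.

Let $\hat F(k)$ be the Fourier coefficients of $F$ in the orthonormal basis. We split $F$ into three parts.

The frequencies $|k|>(1+t)^{-1}$ contribute at most
$$C\sum_k|\hat F(k)|^2\int_0^\infty\mathbf 1_{|k|>(1+t)^{-1}}\frac{dt}{(1+t)^d}\le C\sum_km(k)^{d-1}|\hat F(k)|^2\le C\|mF\|^2 .$$

Let $F_t$ be the part with $0<|k|\le(1+t)^{-1}$. By the Cauchy-Schwarz inequality with the weight $|k|^{5/2}$, and since $d\ge3$,
$$\|F_t\|_\infty^2\le C(1+t)^{-1/2}\sum_{0<|k|\le(1+t)^{-1}}|k|^{5/2}|\hat F(k)|^2 .$$
The integral of this over $t$ is again at most $C\|mF\|^2$.

The zero mode contributes at most $C\lambda^{-1}\ell^{-d}\|F\|^2\le C\lambda\|F\|^2$. $\square$

**Lemma A.3.** *Let $r$ be a local kernel with $\pi r_1=0$, and let $|k|\le C\varepsilon$. Then $\|r_n^k\|_{-Y}\to|r_n|_{-Y}$ for each $n$. Moreover $\|r_n^k\|_{-Y}\le C|r_n|$, with $C$ depending only on $n$ and on the range.*

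*Proof.* For $n=1$ this is immediate. For $n\ge2$, the squared norm is a Riemann sum of mesh $2\pi/\ell$ in the variables $\mathbf k=(k_1,\dots,k_{n-1})$. The transform $\hat r_n$ is continuous and bounded by $C|r_n|$, and $\mathsf Y^{-1}\le(\lambda+\min(1,|\mathbf k|^2))^{-1}$.

For $\eta\le1$, the region $|\mathbf k|\le\eta$ contributes at most $C|r_n|^2(\eta^{d(n-1)-2}+\ell^{-d}/\lambda)$. On compact sets away from the origin the Riemann sums converge. The contribution of large $\mathbf k$ is uniformly small, because the unweighted sum equals $|r_n|^2$ by Parseval's identity and also converges on compact sets. $\square$

**Lemma A.4.** *Let $\xi^\varepsilon(t)$ be bounded in $L^2$, with $\|\xi^\varepsilon(t)-\xi^\varepsilon(t')\|\le C|t-t'|^{1/2}+o(1)$ uniformly on compact time intervals. If $|\theta_\varepsilon|\ge c_0$, then $\int_0^te^{i\theta_\varepsilon t'/\varepsilon}\xi^\varepsilon(t')\,dt'\to0$ in $L^2$, uniformly for $t\le T$.*

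*Proof.* A shift of time by $t_\varepsilon=\pi\varepsilon/|\theta_\varepsilon|$ changes the sign of the exponential. So the integral equals
$$\frac12\int_0^te^{i\theta_\varepsilon t'/\varepsilon}\big(\xi^\varepsilon(t')-\xi^\varepsilon(t'+t_\varepsilon)\big)\,dt'+O(\varepsilon),$$
which tends to zero. $\square$

## REFERENCES

[BEM] O. Benois, R. Esposito and R. Marra, *Equilibrium fluctuations for lattice gases.* Preprint (2000); Ann. Inst. H. Poincaré Probab. Statist. **39** (2003).

[BGS] T. Bodineau, I. Gallagher and L. Saint-Raymond, *The Brownian motion as the limit of a deterministic system of hard-spheres.* Invent. Math. **203** (2016).

[BGSS] T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, *Long-time derivation at equilibrium of the fluctuating Boltzmann equation.* arXiv:2201.04514.

[BM] C. Baranger and C. Mouhot, *Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials.* Rev. Mat. Iberoamericana **21** (2005).

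[Bo] J.-M. Bony, *Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann en dimension 1 d'espace.* Journées Équations aux Dérivées Partielles (1987).

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$.* Comm. Pure Appl. Math. **57** (2004).

[CLO] C.C. Chang, C. Landim and S. Olla, *Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\ge3$.* Probab. Theory Relat. Fields **119** (2001).

[DHM] Y. Deng, Z. Hani and X. Ma, *Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory.* arXiv:2503.01800.

[DMS] J. Dolbeault, C. Mouhot and C. Schmeiser, *Hypocoercivity for linear kinetic equations conserving mass.* Trans. Amer. Math. Soc. **367** (2015).

[EMY] R. Esposito, R. Marra and H.T. Yau, *Navier-Stokes equations for stochastic particle systems on the lattice.* Commun. Math. Phys. **182** (1996).

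[EP] R.S. Ellis and M.A. Pinsky, *The projection of the Navier-Stokes equations upon the Euler equations.* J. Math. Pures Appl. **54** (1975).

[JS] J. Jacod and A.N. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer (2003).

[LP] G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press (2017).

[LY] C. Landim and H.T. Yau, *Fluctuation-dissipation equation of asymmetric simple exclusion processes.* Probab. Theory Relat. Fields **108** (1997).

[O] S. Olla, *Role of conserved quantities in Fourier's law for diffusive mechanical systems.* arXiv:1905.07762.

[OT] S. Olla and C. Tremoulet, *Equilibrium fluctuations for interacting Ornstein-Uhlenbeck particles.* Commun. Math. Phys. **233** (2003).

[OVY] S. Olla, S.R.S. Varadhan and H.T. Yau, *Hydrodynamical limit for a Hamiltonian system with weak noise.* Commun. Math. Phys. **155** (1993).

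[P] A.Ya. Povzner, *On the Boltzmann equation in the kinetic theory of gases.* Mat. Sbornik **58** (1962).

[QY] J. Quastel and H.T. Yau, *Lattice gases, large deviations, and the incompressible Navier-Stokes equations.* Ann. of Math. **148** (1998).

[S] H. Spohn, *Large Scale Dynamics of Interacting Particles*, Springer (1991).

[SVY] S. Sethuraman, S.R.S. Varadhan and H.T. Yau, *Diffusive limit of a tagged particle in asymmetric simple exclusion processes.* Comm. Pure Appl. Math. **53** (2000).

[V] S.R.S. Varadhan, *Nonlinear diffusion limit for a system with nearest neighbor interactions II.* Pitman Res. Notes Math. **283** (1993).
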